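\documentclass[12pt,a4paper]{amsart}
\usepackage[top=35mm, bottom=32mm, left=30mm, right=30mm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\FF}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bt}{b_1^{(2)}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\title[The $f$-invariant for treeable groups]{An Extension of the $f$-Invariant to Surface Groups and Other Treeable Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

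\begin{abstract}
We extend Bowen's $f$-invariant from free groups to all infinite treeable groups with finite first $\ell^2$-Betti number, and in particular to surface groups. The extension is a conjugacy invariant that equals the base entropy on Bernoulli shifts. It satisfies the Abramov--Rokhlin formula, the addition formula for group shifts, and the index formula for subgroups.

The invariant is computed from an invariant random spanning tree of the group. A folding argument shows that it does not depend on the tree, with no boundedness or integrability assumption relating two trees. We also show that no invariant with the same properties exists for a product of two nonabelian free groups.
\end{abstract}

\maketitle

\section{Introduction}

The $f$-invariant of a probability-measure-preserving action of the free group $\FF_r=\langle s_1,\dots,s_r\rangle$ was discovered by Bowen \cite{Bo10a}. For a partition $\alpha$ and a finite subset $K$ of the group, write $\alpha^K=\bigvee_{g\in K}g\alpha$. If $\alpha$ is a generating partition of finite Shannon entropy and $B_n$ is the ball of radius $n$, then
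\begin{equation}\label{eq:bowen}
f(X)=\lim_{n\to\infty}\Bigl((1-2r)H(\alpha^{B_n})+\sum_{j=1}^rH(\alpha^{B_n\cup s_jB_n})\Bigr).
\end{equation}
This number distinguishes Bernoulli shifts of different base entropies. It is also the growth rate of the expected number of microstates over uniformly random permutations \cite{Bo10c}.

Sofic entropy \cite{Bo10d} is defined for many more groups, but it is not additive even under direct products \cite{Au16}. The $f$-invariant takes finite negative values, and this allows it to keep the classical identities. It satisfies the Abramov--Rokhlin formula \cite{Bo10b}, an addition formula for algebraic actions \cite{Bo10b,BG14}, and an index formula, through which Seward \cite{Se14} extended it to virtually free groups. It has been an open problem to find such an invariant for other nonamenable groups, the first case being the fundamental groups of closed surfaces; see \cite{Bo20,BL} for background. We solve this problem for treeable groups with finite first $\ell^2$-Betti number.

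For amenable groups, Rudolph and Weiss \cite{RW00} showed that entropy relative to a factor is unchanged by any rearrangement of orbits that is measurable with respect to that factor. This transfers entropy theory from $\Z$ to all amenable groups. We prove the corresponding statement for the $f$-invariant. The closest earlier result is due to Bowen and Lin \cite{BL}, who proved that the $f$-invariant is preserved by bounded orbit equivalence of free group actions. Their rearrangement may depend on the whole system but must be bounded. Ours is measurable with respect to the conditioning factor and is otherwise arbitrary. Unbounded rearrangements cannot be avoided here, since a closed surface group is not quasi-isometric to a tree.

Let $G$ be a countably infinite group with identity $e$. A \emph{treeing} is a random tree $T$ with vertex set $G$, defined equivariantly on a free probability-measure-preserving action of $G$. Its edges need not lie in a Cayley graph. Its \emph{cost} is $\frac12\E\deg_T(e)$, and $G$ is \emph{treeable} if it has a treeing. By Gaboriau's theorems \cite{Ga00,Ga02}, every treeing has cost $1+\bt(G)$, where $\bt(G)$ is the first $\ell^2$-Betti number. The cost is thus finite when $G$ is finitely generated. Amenable groups, free groups, surface groups and their free products are treeable \cite{Ga00}. So are finitely generated groups that have a planar Cayley graph or are elementarily free \cite{CGMT}.

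Fix finite symmetric sets $e\in D_1\subseteq D_2\subseteq\cdots$ with union $G$, and put
\[
K_n(v)=\{g\in G:\text{the $T$-geodesic from $g$ to $v$ lies in }gD_n\}.
\]
These random finite sets take the place of the balls in \eqref{eq:bowen}. The first result says that the resulting limit forgets the tree.

\begin{theorem}[Independence of the treeing]\label{thm:tree}
Let $G\curvearrowright(X,\mu)$ be a probability-measure-preserving action, and let $\cF$ be an invariant $\sigma$-algebra on which $G$ acts freely. Write $H_x$ for Shannon entropy with respect to the conditional measure at $x$ given $\cF$. Let $T$ be an $\cF$-measurable treeing of finite cost, and let $\alpha$ be a finite partition that generates $X$ relative to $\cF$. Then
\begin{equation}\label{eq:relative}
\int\Bigl((1-\deg_Te)\,H_x\bigl(\alpha^{K_n(e)}\bigr)+\frac12\sum_{v\sim e}H_x\bigl(\alpha^{K_n(e)\cup K_n(v)}\bigr)\Bigr)d\mu(x)
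\end{equation}
is nonincreasing in $n$. Its limit in $[-\infty,\infty)$ does not depend on $T$, $\alpha$ or $(D_n)$.
\end{theorem}

For the trivial two-point extension of $\cF$, the limit is $(1-\operatorname{cost}T)\log2$. So Theorem \ref{thm:tree} is an entropy version of Gaboriau's theorem that treeings of one equivalence relation have equal cost. The proof adapts his use of Stallings folds \cite{Ga00,St83}.

We put a partition at each vertex of a tree and subtract the mutual informations along edges from the entropies at vertices. The infimum of this quantity over generating families is exactly preserved when bounded subtrees are collapsed, and therefore also by subdivisions and folds. Finitely many rounds of these moves turn one treeing into a tree that contains most edges of the other. The additional edges contribute nonpositive terms, which gives one inequality, and symmetry gives the other. Bowen's splitting argument \cite{Bo10a} then identifies the infimum with the limit of \eqref{eq:relative}.

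Taking the tree to be independent of the system gives the invariant. By a \emph{group shift} we mean a closed shift-invariant subgroup of $L^G$, where $L$ is a finite group, with its Haar measure.

\begin{theorem}[The $f$-invariant of a treeable group]\label{thm:main}
Let $G$ be an infinite treeable group with $\bt(G)<\infty$. Let $G\curvearrowright(X,\mu)$ have a generating partition $\alpha$ of finite entropy. For any treeing $T$ of $G$, the limit
\[
f_G(X)=\lim_{n\to\infty}\E\Bigl((1-\deg_Te)\,H\bigl(\alpha^{K_n(e)}\bigr)+\frac12\sum_{v\sim e}H\bigl(\alpha^{K_n(e)\cup K_n(v)}\bigr)\Bigr)
\]
exists in $[-\infty,\infty)$ and depends only on the conjugacy class of the action. Conditioning every entropy on a factor $Y$ gives a relative invariant $f_G(X\mid Y)$. Moreover:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $f_G$ is Bowen's $f$-invariant if $G=\FF_r$, and is Kolmogorov--Sinai entropy if $G$ is amenable.
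\item $f_G(X)\le H(\alpha)$, with equality exactly when the partitions $g\alpha$ are independent.
\item If $X$ is finite, then $f_G(X)=-\bt(G)H(\mu)$.
\item If the factor $Y$ has a generating partition of finite entropy, then
\[
f_G(X)=f_G(Y)+f_G(X\mid Y).
\]
The invariant is additive under direct products.
\item If $N\triangleleft X$ are group shifts and $X/N$ has a generating partition of finite entropy, then $f_G(X)=f_G(N)+f_G(X/N)$.
\item If $\Lambda\le G$ has finite index, then $f_\Lambda(X)=[G:\Lambda]\,f_G(X)$.
\end{enumerate}
\end{theorem}

We know of no earlier invariant with these properties for a one-ended nonamenable group. Some hypothesis on $G$ is needed: for $\FF_2\times\FF_3$, properties (ii) and (v) already contradict each other (Proposition \ref{prop:nogo}).

Section \ref{sec2} sets up mass transport and the entropy functional of a labelled tree. Section \ref{sec3} studies this functional and proves Theorem \ref{thm:tree}. Section \ref{sec4} defines $f_G$ and computes its basic values. Section \ref{sec5} establishes the addition formulas and completes the proof of Theorem \ref{thm:main}.

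\section{Preliminaries}\label{sec2}

All actions preserve a probability measure on a standard Borel space, all partitions are countable, and null sets are ignored. In Sections \ref{sec2} and \ref{sec3} we fix an action $G\curvearrowright(X,\mu)$ and invariant $\sigma$-algebras $\cB\subseteq\cF$. We assume that the factor $(\Omega,\nu)$ corresponding to $\cB$ is essentially free. Trees will be $\cB$-measurable, and entropies will be conditioned on $\cF$.

\subsection{Equivariant graphs and mass transport}

For a finite set $J$, let $G$ act on $G\times J$ by left multiplication in the first coordinate. A graph, map or family of subsets $O(x)$ on $G\times J$ is \emph{equivariant} if it is $\cB$-measurable in $x$ and $O(gx)=gO(x)$. We usually omit $x$ from the notation.

For a nonempty finite set $C\subseteq G\times J$, put $\lambda_C(g)=|C\cap(\{g\}\times J)|/|C|$. Let $\mathcal C$ be an equivariant collection of such sets. Let $a(x,C)$ be $\cB$-measurable and invariant, that is, $a(gx,gC)=a(x,C)$. If $a$ is nonnegative or the expression converges absolutely, define
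\[
\av{a(C)}_{C\in\mathcal C}=\int\sum_{C\in\mathcal C(x)}a(x,C)\lambda_C(e)\,d\mu(x).
\]
This is the total of $a$ per group element. Vertices are treated as one-element sets and edges as two-element sets. The following two facts are standard.

\begin{lemma}[Mass transport]\label{lem:mt}
Let $\mathcal C,\mathcal C'$ be equivariant collections, and let $b(x,C,C')\ge0$ be $\cB$-measurable and invariant. Then
\[
\Bigl\langle\sum_{C'\in\mathcal C'}b(C,C')\Bigr\rangle_{C\in\mathcal C}
=\Bigl\langle\sum_{C\in\mathcal C}b(C,C')\Bigr\rangle_{C'\in\mathcal C'}.
\]
\end{lemma}

\begin{proof}
Put $m(g,g')=\int\sum_{C,C'}b(x,C,C')\lambda_C(g)\lambda_{C'}(g')\,d\mu(x)$. The two sides are $\sum_gm(e,g)$ and $\sum_gm(g,e)$. They agree because invariance gives $m(e,g)=m(g^{-1},e)$.
\end{proof}

\begin{lemma}[Equivariant choices]\label{lem:choice}
An equivariant graph on $G\times J$ with uniformly bounded degrees has an equivariant orientation. It also has equivariant proper colorings of its vertices and of its edges with finitely many colors.
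\end{lemma}

\begin{proof}
By freeness, the maps $(g,j)\mapsto(g^{-1}\omega,j)$ are injective. They identify the graph with a Borel graph of bounded degree on $\Omega\times J$. Orient it by a Borel linear order. A Borel graph of degree at most $\Delta$ has a Borel proper coloring with $\Delta+1$ colors \cite{KST99}. Apply this to the graph and to its line graph, and pull back.
\end{proof}

\subsection{Conditional entropy}

For a partition $\beta$, let $I(\beta\mid\cF)$ be its conditional information function, and set
\[
h(\beta)=\E\bigl(I(\beta\mid\cF)\mid\cB\bigr).
\]
This is a $\cB$-measurable function with integral $H(\beta\mid\cF)$. Let $\cP$ be the set of partitions for which it is essentially bounded. It contains all finite partitions. For $\beta,\gamma\in\cP$, put
\[
h(\beta\mid\gamma)=h(\beta\vee\gamma)-h(\gamma),\qquad
i(\beta;\gamma)=h(\beta)+h(\gamma)-h(\beta\vee\gamma).
\]

The average of $h(\beta)$ over a set $B\in\cB$ is the entropy of $\beta$ given $\cF$ for the measure $\mu(\,\cdot\mid B)$. Hence the Shannon inequalities hold almost everywhere for $h$. In particular, $i(\beta;\gamma)$ is nonnegative and does not decrease when either argument is refined. Refining $\beta$ to $\beta\vee\xi$ raises it by at most $h(\xi\mid\beta)$.

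On a set $B\in\cB$, the function $h(\beta)$ depends only on the restriction of $\beta$ to $B$. It is unchanged if $\beta$ is joined with a $\cB$-measurable partition. We may therefore take joins over a $\cB$-measurable random finite index set $A$. The partition $\bigvee_{w\in A}\beta_w$ records the value of $A$, and on the event $\{A=A_0\}$ it agrees with $\bigvee_{w\in A_0}\beta_w$. Its entropy function is computed separately on each of these events.

\subsection{Labelled trees}

\begin{definition}[Equivariant tree]
An \emph{equivariant tree} is an equivariant graph $\Psi=(V,E)$ which is almost surely a tree, with $V\subseteq G\times J$ for some finite set $J$. It is \emph{spanning} if $0\in J$ and $G\times\{0\}\subseteq V$. It has \emph{finite cost} if $\av{\deg v}_{v\in V}<\infty$.
\end{definition}

A treeing is a spanning equivariant tree with $J=\{0\}$. The extra coordinate makes room for subdivision.

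\begin{definition}[Labelling]
A \emph{labelling} of $\Psi$ is a family $\beta=(\beta_v)_{v\in G\times J}$ in $\cP$ such that $\beta_{gv}=g\beta_v$ and $\beta_v$ is trivial on the event $\{v\notin V\}$. It is \emph{generating} if $\cF$ and the partitions $\beta_v$ generate the $\sigma$-algebra of $X$. Define
\[
F_\Psi(\beta)=\av{h(\beta_v)}_{v\in V}-\av{i(\beta_u;\beta_v)}_{uv\in E},
\qquad
f(\Psi)=\inf_{\beta\text{ generating}}F_\Psi(\beta).
\]
\end{definition}

Since $J$ is finite, the functions $h(\beta_v)$ have a common bound, so $F_\Psi(\beta)\in[-\infty,\infty)$. Enlarging $J$ does not affect $f(\Psi)$. If $\Psi$ has finite cost, then $F_\Psi(\beta)$ is finite, and Lemma \ref{lem:mt} gives
\begin{equation}\label{eq:bethe}
F_\Psi(\beta)=\av{(1-\deg v)\,h(\beta_v)}_{v\in V}+\av{h(\beta_u\vee\beta_v)}_{uv\in E}.
\end{equation}

\section{The properties of the tree functional}\label{sec3}

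\subsection{Collapsing preserves the infimum}

A \emph{collapse} of $\Psi=(V,E)$ is an equivariant map $p:V\to V$ with $p\circ p=p$ whose nonempty fibers are subtrees of uniformly bounded size. Call an edge \emph{internal} if it lies in one fiber. The quotient $\Psi/p$ has vertex set $p(V)$ and an edge $p(u)p(v)$ for each noninternal edge $uv$. It is an equivariant tree, and its edges correspond bijectively to the noninternal edges of $\Psi$.

\begin{lemma}[Collapsing]\label{lem:collapse}
For every collapse $p$, we have $f(\Psi/p)=f(\Psi)$.
\end{lemma}

\begin{proof}
Let $\beta$ be a generating labelling of $\Psi$, and put $\bar\beta_w=\bigvee_{v\in p^{-1}(w)}\beta_v$. The fibers have bounded size, so $\bar\beta$ is a generating labelling of $\Psi/p$. Root the fiber $C=p^{-1}(w)$ at $w$, and list its vertices so that each comes after its parent. Apply the chain rule in this order, keeping only the parent in each condition. This gives
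\[
h(\bar\beta_w)+\sum_{\substack{uv\in E\\u,v\in C}}i(\beta_u;\beta_v)\le\sum_{v\in C}h(\beta_v).
\]
For a noninternal edge $uv$, monotonicity gives $i(\bar\beta_{p(u)};\bar\beta_{p(v)})\ge i(\beta_u;\beta_v)$. By Lemma \ref{lem:mt}, $F_{\Psi/p}(\bar\beta)\le F_\Psi(\beta)$.

Conversely, let $\gamma$ be a generating labelling of $\Psi/p$, and put $\beta_v=\gamma_{p(v)}$ for $v\in V$. A fiber over $w$ with $k$ vertices has $k-1$ internal edges. Its contribution to $F_\Psi(\beta)$ is
\[
k\,h(\gamma_w)-(k-1)\,h(\gamma_w)=h(\gamma_w).
\]
Each noninternal edge contributes the same amount as its image. Hence $F_\Psi(\beta)=F_{\Psi/p}(\gamma)$, and $\beta$ is generating.
\end{proof}

A \emph{fork} in a tree is a triple $(w;u,u')$ in which $u$ and $u'$ are distinct neighbors of $w$. To \emph{fold} it, delete the edge $wu'$, reattach the other edges at $u'$ to $u$, and delete $u'$.

\begin{corollary}[Folding]\label{cor:fold}
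Let $\Psi'$ be obtained from $\Psi$ by folding an equivariant family of pairwise vertex-disjoint forks. Then $\Psi'$ is an equivariant tree and $f(\Psi')=f(\Psi)$.
\end{corollary}

\begin{proof}
In $\Psi$, collapse each fork $(w;u,u')$ to $w$. In $\Psi'$, contract each of the disjoint edges $wu$ to $w$. The two quotients are the same, and the first is a tree. So $\Psi'$ is a tree, and Lemma \ref{lem:collapse} applies to both quotient maps.
\end{proof}

\subsection{Folding one tree onto another}

Let $\Phi$ and $T$ be equivariant trees with the same vertex set $W=G\times J$. Let $D\subseteq G$ be finite and symmetric, with $e\in D$. Call a subset of $W$ \emph{$D$-small} if $g^{-1}g'\in D$ for any two of its elements $(g,j)$ and $(g',j')$. Let $\Phi_D$ consist of the edges of $\Phi$ whose endpoints are joined by a $D$-small geodesic of $T$. Let $T_D$ consist of the $D$-small edges of $T$. Both graphs have degrees at most $|D||J|$.

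\begin{lemma}\label{lem:sequence}
There are equivariant trees $\Psi_0,\Psi_1,\dots$ whose vertex sets contain $W$ and which have the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $f(\Psi_k)=f(\Phi)$ for every $k$.
\item Almost surely, each edge of $T$ whose endpoints lie in one component of $\Phi_D$ is an edge of $\Psi_k$ for all sufficiently large $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Subdivision.} Orient $\Phi_D$ by Lemma \ref{lem:choice}. For each oriented edge $c=(u,v)$ of $\Phi_D$, let $u=w_0,w_1,\dots,w_\ell=v$ be the $T$-geodesic. Replace $c$ by the path
\[
u,\ (w_1,c),\ \dots,\ (w_{\ell-1},c),\ v,
\]
and call the edges of this path \emph{marked}. Leave the other edges of $\Phi$ unchanged and unmarked. Denote the resulting tree by $\Psi_0$.

If $w_t=(g,j)$, we identify the new vertex $(w_t,c)$ with $(g,(j,g^{-1}c))$. Then $\Psi_0$ is an equivariant tree in $G\times J'$, where
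\[
J'=J\sqcup\bigl(J\times(D\times J)^2\bigr)
\]
is finite. Sending the new vertices on each edge $c$ to the initial vertex of $c$ is a collapse with quotient $\Phi$. Thus $f(\Psi_0)=f(\Phi)$.

Define a map $\pi$ from the vertices of $\Psi_0$ to $W$ by $\pi(w_t,c)=w_t$ and $\pi(w)=w$ for $w\in W$. It preserves the $G$-coordinate, so its fibers are finite. It sends marked edges to edges of $T_D$.

\emph{Folding.} Let $(a,b)$ be an oriented edge of $T_D$. A \emph{fork over $(a,b)$} is a fork $(w;u,u')$ such that both its edges are marked and
\[
\pi(w)=a,\qquad\pi(u)=\pi(u')=b.
\]
Only one vertex over $b$ lies in $W$, so we always name the ends so that $u'\notin W$. When such a fork is folded, let the remaining edges keep their marks. No vertex of $W$ is deleted, and $\pi$ still sends marked edges to edges of $T_D$.

By Lemma \ref{lem:choice}, the oriented edges of $T_D$, taken with both orientations, split into finitely many equivariant classes of pairwise disjoint edges. Run through these classes periodically. To pass from $\Psi_k$ to $\Psi_{k+1}$, fold one fork over each edge of the current class that has a fork over it. The $G$-coordinates of such a fork are determined by the edge. We can therefore choose the fork equivariantly by fixing an order on $(J')^3$. The chosen forks are vertex-disjoint, so Corollary \ref{cor:fold} gives (i).

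\emph{Local termination.} Every fold over an edge with terminal vertex $b$ removes a vertex from the finite fiber over $b$. So only finitely many such folds occur. For a fixed edge $ab$ of $T_D$, the marked edges over $ab$ change only when a vertex over $a$ or $b$ is removed. They are therefore eventually constant. From then on there is no fork over $(a,b)$ or $(b,a)$, since such a fork would cause another fold within one period.

Now let $aa'$ be an edge of $T$ with $a,a'$ in one component of $\Phi_D$. They are joined in $\Psi_0$ by a finite path $P$ of marked edges. The image of $P$ in $\Psi_k$ is a walk of marked edges from $a$ to $a'$ with the same projection to $T$. Since $\Psi_k$ is a tree, this walk contains every edge of the geodesic $P_k$ from $a$ to $a'$. Hence $P_k$ is marked and lies over the finitely many edges of $\pi(P)$.

For large $k$ there are no forks over these edges. Then $\pi(P_k)$ is a walk in $T$ from $a$ to $a'$ without backtracking. As $T$ is a tree, this walk is the single edge $aa'$. So $P_k$ has length one, which proves (ii).
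\end{proof}

\begin{proposition}[Comparison of trees]\label{prop:compare}
If $\Phi$ and $T$ are spanning equivariant trees, then $f(\Phi)=f(T)$.
\end{proposition}

\begin{proof}
Choose one finite set $J$ for both trees. In each tree, attach every missing vertex $(g,j)$ as a leaf at $(g,0)$. By Lemma \ref{lem:collapse} this changes neither value. So we may assume that both vertex sets equal $W=G\times J$.

Let $\beta$ be a generating labelling of $T$. Fix $D$, and take the trees $\Psi_k$ of Lemma \ref{lem:sequence}. Putting the trivial partition at each vertex outside $W$ makes $\beta$ a generating labelling of $\Psi_k$. Mutual information is nonnegative, so
\[
f(\Phi)=f(\Psi_k)\le F_{\Psi_k}(\beta)
\le\av{h(\beta_v)}_{v\in W}-\av{i(\beta_u;\beta_v)}_{uv\in E(T)\cap E(\Psi_k)}.
\]
Let $E_D$ be the set of edges of $T$ whose endpoints lie in one component of $\Phi_D$. Fatou's lemma and Lemma \ref{lem:sequence}(ii) give
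\[
f(\Phi)\le\av{h(\beta_v)}_{v\in W}-\av{i(\beta_u;\beta_v)}_{uv\in E_D}.
\]
Let $D$ increase to $G$. Then $\Phi_D$ increases to the connected graph $\Phi$, so $E_D$ increases to $E(T)$. By monotone convergence, $f(\Phi)\le F_T(\beta)$. Hence $f(\Phi)\le f(T)$, and exchanging the trees gives equality.
\end{proof}

\subsection{The limit formula}

It remains to compute the infimum from a single generator. In this subsection $\Psi=(V,E)$ has finite cost, and $F=F_\Psi$.

A \emph{bounded family} is an equivariant family $S=(S_w)_{w\in V}$ of subtrees with $w\in S_w$, for which there is a constant $M$ such that $|S_w|\le M$ and each vertex lies in at most $M$ of the sets $S_w$. For a labelling $\alpha$, define a labelling $\alpha^S$ by
\[
\alpha^S_v=\bigvee_{w:\,v\in S_w}\alpha_w.
\]
An \emph{exhaustion} is a sequence of bounded families $S^n$ such that $S^n_w$ increases to $V$ for every $w\in V$. In the \emph{standard exhaustion}, $S^n_w$ is the component of $w=(g,j)$ in the subgraph induced on $V\cap(gD_n\times J)$.

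The next lemma is a version of Bowen's monotonicity under splittings \cite{Bo10a}.

\begin{lemma}[Splitting]\label{lem:split}
Let $\xi,\alpha$ be labellings, and let $S,S'$ be bounded families with $S_w\subseteq S'_w$ for all $w$. Then
\[
F(\xi\vee\alpha^{S'})\le F(\xi\vee\alpha^S).
\]
\end{lemma}

\begin{proof}
Intersecting $S'_w$ with the successive neighborhoods of $S_w$ leads from $S$ to $S'$ in boundedly many steps. So we may assume that every vertex of $S'_w\setminus S_w$ has a neighbor in $S_w$.

Write $\gamma=\xi\vee\alpha^S$ and $\gamma'=\xi\vee\alpha^{S'}$. For adjacent vertices $u,v$, let $\delta_{uv}$ be the join of those $\alpha_w$ with $u\in S_w$ and $v\in S'_w$. Up to $\cB$-measurable partitions, $\gamma_u$ refines $\delta_{uv}$, and $\gamma'_v=\gamma_v\vee\bigvee_{u\sim v}\delta_{uv}$. Therefore
\[
h(\gamma'_v)-h(\gamma_v)\le\sum_{u\sim v}h(\delta_{uv}\mid\gamma_v).
\]
For each edge $uv$, we have
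\begin{align*}
i(\gamma'_u;\gamma'_v)&\ge i(\gamma_u\vee\delta_{vu};\gamma_v\vee\delta_{uv})\\
&=h(\gamma_u\vee\delta_{vu})+h(\gamma_v\vee\delta_{uv})-h(\gamma_u\vee\gamma_v)\\
&=i(\gamma_u;\gamma_v)+h(\delta_{vu}\mid\gamma_u)+h(\delta_{uv}\mid\gamma_v).
\end{align*}
By Lemma \ref{lem:mt}, the edge term of $F$ increases by at least as much as the vertex term.
\end{proof}

\begin{proposition}[Limit formula]\label{prop:limit}
For every generating labelling $\alpha$ and every exhaustion $(S^n)$, the sequence $F(\alpha^{S^n})$ is nonincreasing and converges to $f(\Psi)$.
\end{proposition}

\begin{proof}
Write $\alpha^n=\alpha^{S^n}$. The sequence is nonincreasing by Lemma \ref{lem:split}. Its terms are at least $f(\Psi)$, since each $\alpha^n$ is generating.

On the event $\{v\in V\}$, the $\sigma$-algebras $\cF\vee\alpha^n_v$ increase to the full $\sigma$-algebra. Continuity of conditional entropy thus gives, for every labelling $\xi$,
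\begin{equation}\label{eq:martingale}
h(\xi_v\mid\alpha^n_v)\downarrow0\quad\text{almost surely}.
\end{equation}
These functions are uniformly bounded. The same statement holds for every other generating labelling.

Let $\beta$ be a generating labelling and let $\varepsilon>0$. Choose $\ell$ with $\av{h(\alpha_v\mid\beta^\ell_v)}_{v\in V}<\varepsilon$, and put $\xi=\alpha\vee\beta^\ell$. Passing from $\beta^\ell$ to $\xi$ raises the vertex term by less than $\varepsilon$ and does not lower any mutual information. Together with Lemma \ref{lem:split}, this gives
\[
F(\xi\vee\alpha^n)\le F(\xi)\le F(\beta^\ell)+\varepsilon\le F(\beta)+\varepsilon
\]
for all $n$.

Removing $\xi$ from $\xi\vee\alpha^n$ does not raise the vertex term. It lowers the mutual information on an edge $uv$ by at most $h(\xi_u\mid\alpha^n_u)+h(\xi_v\mid\alpha^n_v)$. Hence
\[
F(\alpha^n)\le F(\beta)+\varepsilon+\av{\deg(v)\,h(\xi_v\mid\alpha^n_v)}_{v\in V}.
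\]
The last term tends to zero by \eqref{eq:martingale}, finiteness of the cost, and dominated convergence. Taking the infimum over $\beta$ and $\varepsilon$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tree}]
Take $\cB=\cF$, so that $h(\beta)(x)=H_x(\beta)$. Label the vertex $g$ of $T$ by $g\alpha$. For the standard exhaustion, $\alpha^{S^n}_v=\alpha^{K_n(v)}$. By \eqref{eq:bethe}, the integral \eqref{eq:relative} equals $F_T(\alpha^{S^n})$. Proposition \ref{prop:limit} shows that it decreases to $f(T)$, whose definition involves neither $\alpha$ nor $(D_n)$. By Proposition \ref{prop:compare}, $f(T)$ does not depend on $T$.
\end{proof}

For free groups we obtain the analogue of the Rudolph--Weiss theorem. Recall from \cite{Bo10b} that the $f$-invariant relative to $\cF$ is given by \eqref{eq:bowen} with every entropy conditioned on $\cF$.

\begin{corollary}
Let $a,b$ be free actions of $\FF_r$ on $(X,\mu)$ with the same orbits, and write $b(g)x=a(c(g,x))x$. Let $\cF$ be an $a$-invariant $\sigma$-algebra on which $a$ is free and for which every $c(g,\cdot)$ is measurable. If $a$ has a finite generating partition relative to $\cF$, then $a$ and $b$ have the same $f$-invariant relative to $\cF$.
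\end{corollary}

\begin{proof}
Each transformation of either action agrees, on the pieces of a countable $\cF$-measurable partition, with transformations of the other. So $\cF$ is $b$-invariant, and the two actions have the same relative generators.

Identify the orbit of $x$ with $\FF_r$ by $g\mapsto a(g^{-1})x$. The Schreier graphs of $a$ and $b$ become two $\cF$-measurable treeings of degree $2r$. In each of them the balls form an exhaustion. Proposition \ref{prop:limit} identifies the two infima with the two relative $f$-invariants, and Proposition \ref{prop:compare} shows that they agree.
\end{proof}

\section{A conjugacy invariant for treeable groups}\label{sec4}

Assume now that $G$ is treeable and $\bt(G)<\infty$. Let $T$ be a treeing defined on a free action $G\curvearrowright(\Omega,\nu)$. Let $G\curvearrowright(X,\mu)$ be any action and $\cA$ an invariant $\sigma$-algebra. Suppose that $\alpha$ has finite entropy and generates $X$ relative to $\cA$. Put
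\begin{equation}\label{eq:Fn}
F_n(\alpha\mid\cA)=\E\Bigl((1-\deg_Te)H\bigl(\alpha^{K_n(e)}\mid\cA\bigr)+\frac12\sum_{v\sim e}H\bigl(\alpha^{K_n(e)\cup K_n(v)}\mid\cA\bigr)\Bigr),
\end{equation}
where the expectation is over $T$. We omit $\cA$ when it is trivial.

\begin{proposition}[Definition of the invariant]\label{prop:def}
The sequence $F_n(\alpha\mid\cA)$ is nonincreasing. Its limit $f_G(X\mid\cA)$ does not depend on $\alpha$, $(D_n)$, $\Omega$ or $T$, and it is at most $H(\alpha\mid\cA)$.
\end{proposition}

\begin{proof}
Apply Section \ref{sec3} to the product action on $\Omega\times X$. Take $\cB$ to be the $\sigma$-algebra of $\Omega$, and put $\cF=\cB\vee\cA$. For a partition $\gamma$ of $X$, the function $h(\gamma)$ is the constant $H(\gamma\mid\cA)$. So $(g\alpha)_{g\in G}$ is a generating labelling of $T$. By Proposition \ref{prop:limit}, $F_n(\alpha\mid\cA)$ decreases to $f(T)$. This number is independent of $\alpha$ and $(D_n)$, and it is at most the vertex term $H(\alpha\mid\cA)$ of this labelling.

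The expression \eqref{eq:Fn} depends on $T$ only through its distribution. Given treeings on $\Omega_1$ and $\Omega_2$, we may therefore lift both to $\Omega_1\times\Omega_2$ without changing either limit. Proposition \ref{prop:compare} shows that the limits are equal.
\end{proof}

A conjugacy carries generating partitions to generating partitions and preserves their entropies. Hence $f_G$ is a conjugacy invariant.

\begin{proposition}[Bernoulli and finite actions]\label{prop:values}
Let $\alpha$ be a generating partition of finite entropy. Then $f_G(X)=H(\alpha)$ if and only if the partitions $g\alpha$ are independent. If $X$ is finite, then $f_G(X)=-\bt(G)H(\mu)$.
\end{proposition}

\begin{proof}
Use the standard exhaustion $(S^n)$. If the translates of $\alpha$ are independent, then
\[
h(\alpha^{S^n}_v)=H(\alpha)\,|\{g:v\in S^n_g\}|,\qquad
i(\alpha^{S^n}_u;\alpha^{S^n}_v)=H(\alpha)\,|\{g:u,v\in S^n_g\}|.
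\]
Each finite tree $S^n_g$ has one more vertex than it has edges. Lemma \ref{lem:mt} gives $F_n(\alpha)=H(\alpha)$ for all $n$.

If the translates are not independent, choose a finite set $A\subseteq G$ with $H(\alpha^A)<|A|H(\alpha)$. Choose $n$ so that $A\subseteq S^n_e$ with positive probability. Join distinct elements $g,g'$ when $gD_n\cap g'D_n\ne\varnothing$, and color this graph by Lemma \ref{lem:choice}. For some color class $Q$, the event $\{e\in Q,\ A\subseteq S^n_e\}$ has positive probability.

Collapse each of the disjoint trees $S^n_g$, $g\in Q$, to $g$, and fix all other vertices. Label the vertex with fiber $C$ by $\alpha^C$. We always have $H(\alpha^C)\le|C|H(\alpha)$, and the inequality is strict when $C$ contains a translate of $A$. Dropping the edge term and using Lemmas \ref{lem:collapse} and \ref{lem:mt}, we get
\[
f_G(X)\le\av{H(\alpha^C)}_C<\av{|C|H(\alpha)}_C=H(\alpha).
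\]

Finally, let $X$ be finite and let $\alpha$ be the partition into points. Every entropy in \eqref{eq:Fn} equals $H(\mu)$. Thus $F_n(\alpha)=(1-\operatorname{cost}T)H(\mu)=-\bt(G)H(\mu)$.
\end{proof}

\begin{proposition}[Free and amenable groups]\label{prop:classical}
For $G=\FF_r$, the invariant $f_G$ is given by \eqref{eq:bowen}. For amenable $G$, it equals Kolmogorov--Sinai entropy.
\end{proposition}

\begin{proof}
For $\FF_r$, take the Cayley tree over any free action, and take $D_n=B_n$. Then $K_n(v)=vB_n$, and \eqref{eq:Fn} is the expression in \eqref{eq:bowen}.

Let $G$ be amenable. By \cite{OW80}, a free action of $G$ has the same orbits as a free action of $\Z$. This gives a treeing that is a directed bi-infinite path, and hence an invariant random total order $\prec$ on $G$. Let $P_m$ be the set of the $m$ immediate predecessors of $e$. Use the exhaustion by balls of the path, and transport each edge term in \eqref{eq:bethe} to the last vertex that it involves. We obtain
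\[
F_T(\alpha^{S^n})=\E\,H\bigl(\alpha\mid\alpha^{P_{2n+1}}\bigr)\longrightarrow\E\,H\Bigl(\alpha\Bigm|\bigvee_{g\prec e}g\alpha\Bigr).
\]
The Kieffer--Pinsker formula \cite{Ki75,AMR21} states that, for any invariant random total order on an amenable group, the last expression is the Kolmogorov--Sinai entropy of the process generated by $\alpha$.
\end{proof}

\section{The addition formulas}\label{sec5}

We keep the assumptions of Section \ref{sec4}. The first two results extend those of \cite{Bo10b,BG14}, and the third extends that of \cite{Se14}.

\begin{proposition}[Abramov--Rokhlin formula]\label{prop:chain}
Let $Y$ be a factor of $X$ with $\sigma$-algebra $\cA$. If $X$ and $Y$ have generating partitions $\alpha$ and $\eta$ of finite entropy, then
\[
f_G(X)=f_G(Y)+f_G(X\mid\cA).
\]
Moreover, $f_G$ is additive under direct products.
\end{proposition}

\begin{proof}
Work on $\Omega\times X$ with $\cF=\cB$ and the standard exhaustion. Put
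\[
a(m,n)=F_T(\alpha^{S^m}\vee\eta^{S^n}).
\]
By Lemma \ref{lem:split}, this is nonincreasing in each variable. Since $a(n,n)=F_n(\alpha\vee\eta)$, its infimum is $f_G(X)$, and the infimum may be taken one variable at a time.

By \eqref{eq:bethe}, the difference $a(m,n)-F_n(\eta)$ equals
\[
\E\Bigl((1-\deg_Te)H\bigl(\alpha^{K_m(e)}\mid\eta^{K_n(e)}\bigr)+\frac12\sum_{v\sim e}H\bigl(\alpha^{K_m(e)\cup K_m(v)}\mid\eta^{K_n(e)\cup K_n(v)}\bigr)\Bigr).
\]
For fixed $m$, these conditional entropies are at most $2|D_m|H(\alpha)$. As $n\to\infty$, the conditioning partitions increase to $\cA$. Since the degree is integrable, dominated convergence gives
\[
\lim_{n\to\infty}a(m,n)=f_G(Y)+F_m(\alpha\mid\cA).
\]
Now let $m\to\infty$.

For a product $X_1\times X_2$, conditioning on $X_2$ does not change the entropy of a partition of $X_1$. By \eqref{eq:Fn}, $f_G(X_1\times X_2\mid X_2)=f_G(X_1)$, which gives additivity.
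\end{proof}

\begin{corollary}[Group shifts]\label{cor:yuz}
Let $N\triangleleft X\le L^G$ be group shifts such that $X/N$ has a generating partition of finite entropy. Then $f_G(X)=f_G(N)+f_G(X/N)$.
\end{corollary}

\begin{proof}
Let $\alpha$ be the partition by the coordinate at $e$. For a finite set $K\subseteq G$, let $N_K$ be the projection of $N$ to $L^K$. Given the coset $xN$, the restriction $x|_K$ is uniform on a coset of $N_K$. Hence $H(\alpha^K\mid X/N)=\log|N_K|$, which is also the entropy of $\alpha^K$ for the Haar measure of $N$. By \eqref{eq:Fn}, $f_G(X\mid X/N)=f_G(N)$. Apply Proposition \ref{prop:chain}.
\end{proof}

For example, let $G$ be the fundamental group of a closed orientable surface of genus $k\ge2$, so that $\bt(G)=2k-2$. Let $L$ be a finite abelian group, embedded in $L^G$ as the constant configurations. Taking differences along generators identifies $L^G/L$ with a group shift. Proposition \ref{prop:values} and Corollary \ref{cor:yuz} give
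\[
f_G(L^G/L)=(2k-1)\log|L|.
\]
The sofic entropy of these actions was studied by Gaboriau and Seward \cite{GS19}.

\begin{proposition}[Index formula]\label{prop:index}
If $\Lambda\le G$ has finite index and $X$ has a generating partition $\alpha$ of finite entropy, then $f_\Lambda(X)=[G:\Lambda]\,f_G(X)$.
\end{proposition}

\begin{proof}
The group $\Lambda$ is treeable and $\bt(\Lambda)=[G:\Lambda]\,\bt(G)$ \cite{Ga00,Ga02}. Write $G=\bigsqcup_{j\in J}\Lambda t_j$ with $t_0=e$. The partition $\bigvee_jt_j\alpha$ generates for $\Lambda$, so $f_\Lambda(X)$ is defined.

Identify $G$ with $\Lambda\times J$ by $gt_j\leftrightarrow(g,j)$. Then $T$ is a spanning $\Lambda$-equivariant tree of finite cost. The labelling $(g\alpha)_{g\in G}$ and the standard exhaustion for $G$ are also a generating labelling and an exhaustion for $\Lambda$. For a $G$-invariant function, the average $\av{\cdot}$ formed for $\Lambda$ is $|J|$ times the average formed for $G$. By Proposition \ref{prop:limit}, the value $f(T)$ computed for $\Lambda$ is $|J|f_G(X)$.

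This computation is unchanged if $\Omega$ is multiplied by a free $\Lambda$-action carrying a treeing of $\Lambda$. Proposition \ref{prop:compare}, applied to $\Lambda$, then gives $f(T)=f_\Lambda(X)$.
\end{proof}

The addition formula is what restricts the class of groups.

\begin{proposition}[An obstruction for products]\label{prop:nogo}
Let $\Gamma=\FF_r\times\FF_s$ with $r,s\ge2$. No conjugacy invariant of $\Gamma$-actions with finite generating partitions, with values in $[-\infty,\infty)$, has properties \textup{(ii)}, \textup{(iii)} and \textup{(v)} of Theorem \ref{thm:main}. If $(r,s)\ne(2,2)$, none has properties \textup{(ii)} and \textup{(v)}.
\end{proposition}

\begin{proof}
Suppose that $\varphi$ satisfies (ii) and (v). The product of the two Cayley trees is a contractible square complex on which $\Gamma$ acts freely. It has $c_0=1$, $c_1=r+s$ and $c_2=rs$ orbits of cells. Let $C^k$ be the group of all $\Z/2\Z$-valued $k$-cochains, and let $Z^k$ be the subgroup of cocycles.

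Each $C^k$ is a Bernoulli shift, so $\varphi(C^k)=c_k\log2$. Contractibility gives $C^0/Z^0\cong Z^1$ and $C^1/Z^1\cong C^2$. Two applications of (v) yield
\[
\varphi(Z^0)=(c_0-c_1+c_2)\log2=(r-1)(s-1)\log2.
\]
But $Z^0$ is the trivial action on two points. Property (iii) requires $\varphi(Z^0)\le0$, and property (ii) requires $\varphi(Z^0)\le\log2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Proposition \ref{prop:def} gives the existence and invariance of $f_G$ and of its relative version, together with the bound $f_G(X)\le H(\alpha)$. Part (i) is Proposition \ref{prop:classical}. The equality case in (ii) and part (iii) are Proposition \ref{prop:values}. Parts (iv), (v) and (vi) are Proposition \ref{prop:chain}, Corollary \ref{cor:yuz} and Proposition \ref{prop:index}, respectively.
\end{proof}

\end{document}
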